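# Domain areas and memory of the initial state in two-dimensional curvature-driven coarsening

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the areas of domains and hulls in two-dimensional curvature-driven coarsening from independent spins of mean $m_0$. The hull distribution is known exactly for $m_0=0$, while the domain distribution has been available only in a mean-field approximation. We remove both the approximation and the restriction to $m_0=0$. For $m_0=0$ we prove that the density of domains with area above $A$ scales as $F(A/\lambda t)/\lambda t$, where $\lambda$ is a material constant and $F$ is an exact average over continuum percolation loops. At small $x$, $F(x)$ equals the hull function $2c_h/(1+x)$ to all orders and differs from it by an essential singularity, so the accepted formula is not exact for any choice of its parameters. At large $x$ it decays as $x^{-96/91}$. For $m_0>0$ the distributions depend on a second variable, $m_0(\lambda t)^{3/8}$, and they determine the magnetization, which is proved to be of order $\min\{1,m_0(\lambda t)^{3/8}\}$. The correlation with the initial state, averaged over a region of the size of a domain, is of order $t^{-5/8}$. This gives the value $5/4$ conjectured by Fisher and Huse for the autocorrelation exponent.

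## I. Introduction

This paper concerns the coarsening of a non-conserved scalar order parameter in two dimensions [1]. A *domain* is a connected region of one phase, and its *hull* is its outer boundary. The hulls that bound it from the inside enclose its *holes*.

When walls move by curvature, every hull loses enclosed area at the same rate $\lambda$. Arenzon, Bray, Cugliandolo and Sicilia [2,3] combined this fact with the percolation result of Cardy and Ziff [4]. For a disordered and unbiased initial state they found the density of hull enclosed areas
$$n_h(A,t)=\frac{2c_h}{(A+\lambda t)^2},\qquad c_h=\frac1{8\pi\sqrt3}.\tag{1}$$
For domains, Ref. [3] replaced the number of holes by its mean and expanded in $c_h$, which gave
$$n_d(A,t)\simeq\frac{2c_d(\lambda_dt)^{\tau'-2}}{(A+\lambda_dt)^{\tau'}},\qquad \tau'=\frac{187}{91}.\tag{2}$$
Later work has continued to use this form [5]. To our knowledge, neither dynamic scaling for domains nor the status of Eq. (2) has been established.

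We treat the domains without approximation. Let $N_h(A,t)$ and $N_d(A,t)$ be the numbers per unit area of hulls and of domains with area larger than $A$. We prove that $\lambda tN_d(A,t)$ converges to a function $F(A/\lambda t)$, given in Eq. (20), and that
$$c\,e^{-C/x}\le\frac{2c_h}{1+x}-F(x)\le C\,e^{-c/x}\qquad(0<x<1),\tag{3}$$
$$F(x)\asymp(1+x)^{-96/91}\qquad(x\ge0).\tag{4}$$
Here and below $c$ and $C$ are positive constants that may change from line to line, and $f\asymp g$ means $cg\le f\le Cg$.

We also allow an initial magnetization $m_0$. Hulls with the $+$ and the $-$ phase just inside must then be counted separately, and Eq. (1) generalizes to
$$N_h^\pm(A,t)\simeq\frac{H\big(\pm m_0(A+\lambda t)^{3/8}\big)}{A+\lambda t},\qquad H(0)=c_h.\tag{5}$$
The imbalance between the two species fixes the magnetization. We prove that
$$m(t)\asymp\min\{1,\;m_0(\lambda t)^{3/8}\},\tag{6}$$
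uniformly for $\lambda t\ge1$ and $0<m_0\le1/2$.

Equation (6) bears on an old question. A weak bias grows as $m_0t^{(2-\bar\lambda)/2}$, where $\bar\lambda$ is the exponent that governs the correlation with the initial state [6,7]. Fisher and Huse [8] argued that $1\le\bar\lambda\le5/4$, the upper bound coming from percolation, and conjectured that $\bar\lambda=5/4$. Gaussian closure theories give $1$ or about $1.29$ [1,9]. A recent simulation, which still quotes $5/4$ as a conjecture, finds $1.2534(34)$ [10]. Equation (6) gives $\bar\lambda=5/4$. The idea that percolation is relevant here belongs to Fisher and Huse. Our new ingredient is that the region affected by reversing one initial spin evolves exactly like a domain, so its area can be computed.

Section II defines the initial state and lists the percolation results that we use. Section III derives exact identities valid at all times. Section IV treats the area distributions, and Sect. V the magnetization and correlations. Two appendices contain an estimate on thin domains and the passage to the continuum.

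## II. Initial distributions

The plane is tiled by hexagonal cells of unit area. They carry independent spins $\sigma=\pm1$ of mean $m_0\in[0,1/2]$. This is site percolation on the triangular lattice with $p=(1+m_0)/2$. It is exactly critical at $m_0=0$, so no assumption about an early approach to criticality is needed.

The boundaries between unlike cells are disjoint simple closed polygons, the initial hulls. A hull $\gamma$ has enclosed area $a_\gamma$, and the cells lining its inside have a common sign $\sigma_\gamma$. We call the initial domains *clusters*, and write $B(y,R)$ for the disc of centre $y$ and radius $R$.

### A. Area distributions

Let $n^\pm(a)$ be the density of hulls with sign $\pm$ and area $a$, and $N^\pm(a)$ the density of those with area above $a$. At $m_0=0$ Cardy and Ziff [4] found
$$N^\pm(a)\sim c_h/a\qquad(a\to\infty).\tag{7}$$
We use this only to identify the constant $c_h$.

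### B. Crossings and arms

Set $\xi=m_0^{-4/3}$, with $\xi=\infty$ at $m_0=0$. Up to constant factors this is the percolation correlation length [11–13]. In what follows $K$ is any fixed number, on which constants may depend.

*Crossings* [11,12]. On scales between a microscopic length and $K\xi$, a corridor or ring of fixed shape contains a path of prescribed sign along it with probability at least $c$. Such events for one sign are positively correlated. A corridor of width $w\le K\xi$ and length $R$ is therefore followed with probability at least $e^{-CR/w}$. A path of $-$ cells joins a disc of radius $\xi$ to distance $R$ with probability at most $Ce^{-cR/\xi}$.

The number of hulls of diameter at least $R$ that meet $B(0,KR)$ has an exponential tail, uniformly in $R$ and $m_0$. In particular,
$$\text{density of hulls with diameter}\ge R\ \le\ C/R^2.\tag{8}$$

*One arm* [14]. At $m_0=0$, the probability that a $+$ path crosses an annulus of radii $R_1<R_2$ is
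$$\pi_1(R_1,R_2)\asymp(R_1/R_2)^\eta,\qquad\eta=5/48.\tag{9}$$
For any $M$, this holds for $R_2/R_1\le M$ and $R_1$ large enough, with constants independent of $M$.

*Four arms* [11–13,15]. The probability that four paths of alternating signs join the neighbours of a cell to distance $R$ is
$$\pi_4(R)\asymp R^{-5/4}\qquad(1\le R\le K\xi).\tag{10}$$
By Kesten's separation theorem [11,12], it costs only a constant factor to require that the arms continue along prescribed corridors of size proportional to $R$, with corridors of opposite signs disjoint.

### C. Continuum limit

Let $s\to\infty$ at fixed $z=m_0s^{3/8}$, and divide lengths by $\sqrt s$. The set of oriented hulls then converges in law, for the uniform distance between curves, to a random set of loops $\Gamma_z$. For $z=0$ this is the theorem of Camia and Newman [16]. For $z>0$ it is Theorem 1.2 of a preprint by Yao [17], combined with the asymptotics $\pi_4(R)\sim CR^{-5/4}$ at criticality [13]. Only the existence of scaling functions at $z>0$ will depend on Ref. [17].

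## III. Some general results

### A. The dynamics

Each hull moves with normal velocity $v=-(\lambda/2\pi)\kappa$, where $\kappa$ is its curvature. We write
$$s=\lambda t,\qquad r=\sqrt s.$$

Two properties of this motion are needed [18]. First, a simple polygon becomes smooth at once, stays simple and shrinks to a point. By the Gauss–Bonnet theorem an initial enclosed area $a$ becomes
$$g(a)=(a-s)_+=a-\min(a,s).\tag{11}$$
Second, if the regions enclosed by two curves are nested, or disjoint, they remain so. This comparison principle allows the curves to touch.

A circle of radius $r$ survives beyond time $t$. Hence a hull that initially avoids $B(y,r)$ cannot sweep over $y$ by that time. The order parameter is therefore given by a finite sum,
$$\phi(y,t)=\phi(y,0)+2\sum_\gamma\sigma_\gamma\big[\mathbf 1_{\gamma(t)}(y)-\mathbf 1_{\gamma(0)}(y)\big],\tag{12}$$
where $\mathbf 1_\gamma$ is the indicator of the interior of $\gamma$. For the same reason, every point of a domain at time $t$ lies within distance $r$ of the cluster from which that domain evolved.

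### B. The area of a domain

Take a cluster of $S$ cells with hull area $a_0$ and holes of areas $a_1\ge a_2\ge\dots$, so that $a_0=S+\sum_{i\ge1}a_i$. Its area at time $t$ is
$$g(a_0)-\sum_{i\ge1}g(a_i)=(W-s)_+,\qquad W=S+\sum_{i\ge1}\min(a_i,s).\tag{13}$$
Indeed, if $a_0\le s$ then $W=a_0$ and both sides vanish. If $a_0>s$ then $W>s$, and Eq. (11) gives the identity. Equation (13) is the exact solution of the rate equation that Ref. [3] treated in mean field.

Suppose that the cluster contains $Z$ circuits which, together with their interiors, occupy disjoint regions of area at least $s$. Each region consists of cells of the cluster and of whole holes, so it contributes at least $s$ to $W$. Thus
$$W\ge Zs.\tag{14}$$

### C. A sum rule

Averaging Eq. (12) over space and over initial states gives
$$m(t)=m_0-2\sum_a\min(a,s)\,[n^+(a)-n^-(a)]=m_0+2\int_0^sda\,[N^-(a)-N^+(a)].\tag{15}$$

Large hulls enter only through their signed number, and this is a local quantity. Since a hull turns through a total angle $2\pi$, $\sigma_\gamma$ is a sum over its vertices. A vertex surrounded by one $+$ and two $-$ cells contributes $1/6$, and the opposite arrangement contributes $-1/6$. With two vertices per cell one recovers the Sykes–Essam relation [19],
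$$\sum_a[n^+(a)-n^-(a)]=p(1-p)(1-2p).$$
Writing $\min(a,s)=s-(s-a)_+$ in Eq. (15), we obtain
$$m(t)=m_0+\frac s2\,m_0(1-m_0^2)+2\sum_{a<s}(s-a)\,[n^+(a)-n^-(a)].\tag{16}$$
At fixed $t$ each term is the mean of a function of finitely many spins. Hence $m(t)$ is a polynomial in $m_0$.

### D. Reversing one spin

Let $Q$ be the cell at the origin and $\sigma_0$ its spin. Six lattice edges point away from the corners of $Q$, and an even number $2k$ of them separate unlike cells. Following the hulls from these edges until they return to $Q$ gives $k\le3$ disjoint arcs, which do not depend on $\sigma_0$.

The union of $Q$ and the arcs leaves one unbounded face and $k$ bounded faces. Let the bounded faces have boundaries $\gamma_1,\dots,\gamma_k$ and areas $b_1\ge\dots\ge b_k$. The boundary $\gamma_0$ of the unbounded face encloses the area $b_0=1+\sum_{i\ge1}b_i$.

The cells lining any one face have a common sign. The boundary of that face is a hull precisely when $\sigma_0$ has the opposite sign. Each edge of $Q$ belongs to exactly one face, so $\gamma_0,\dots,\gamma_k$ are all the hulls that depend on $\sigma_0$.

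Now change $\sigma_0$ from $-$ to $+$. For a bounded face, either a $+$ hull is removed or a $-$ hull is created. For the unbounded face, either a $-$ hull is removed or a $+$ hull is created. By Eq. (12), the two evolutions differ in all cases by
$$\tfrac12\big[\phi_+(y,t)-\phi_-(y,t)\big]=\mathbf 1_{\gamma_0(t)}(y)-\sum_{i=1}^k\mathbf 1_{\gamma_i(t)}(y).\tag{17}$$
By the comparison principle, the right-hand side is the indicator of a region $D(t)$. This region is a domain with $S=1$ and $k$ holes. Equation (13) gives its area,
$$\Psi=\Big[1+\sum_{i=1}^k\min(b_i,s)-s\Big]_+.\tag{18}$$

According to Sect. III C, the magnetization is the mean per cell of a sum of translates of a local function. For such a sum, the derivative of the mean with respect to $p$ equals the mean change of the sum when one spin is raised (Russo's formula [12]). Here the change is
$$2-2\min(b_0,s)+2\sum_{i\ge1}\min(b_i,s)=2\Psi.$$
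Since $dm_0=2\,dp$,
$$\frac{\partial m(t)}{\partial m_0}=\langle\Psi\rangle\ge0.\tag{19}$$
As a check, for $m_0=0$ and $1\le s\le2$, Eqs. (16) and (18) both give $1+s/2-5(s-1)/32$.

## IV. Statistics of areas

### A. Scaling

A hull of area $a$ surrounds $a$ cells. Densities can therefore be computed by summing over the hulls that surround the origin, with weight $1/a$. Put $\alpha_\gamma=a_\gamma/s$. Equation (13) shows that $sN_d(xs,t)$ is exactly equal to
$$\Big\langle\sum_{\gamma\text{ around }0}\frac1{\alpha_\gamma}\,\mathbf 1\Big\{(\alpha_\gamma-1)_+-\sum_{\gamma'}(\alpha_{\gamma'}-1)_+>x\Big\}\Big\rangle,\tag{20}$$
where $\gamma'$ runs over the hulls immediately inside $\gamma$.

Only hulls with area above $s$ contribute. In Appendix B we show that, as $t\to\infty$ at fixed $z$, Eq. (20) converges to the same average over $\Gamma_z$, at every $x$ where the latter is continuous. The limit at $z=0$ defines $F(x)$. It contains no adjustable parameter.

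The same argument applies to each sign separately, and to hulls. In particular, $aN^\pm(a)$ has a limit $H(\pm u)$ at fixed $u=m_0a^{3/8}$, for all but at most countably many $u$. Since $N_h^\pm(A,t)=N^\pm(A+s)$, Eq. (5) follows.

In the rest of this section $m_0=0$. Bounds obtained at continuity points of $F$ extend to all $x$, because $F$ is right-continuous.

### B. Small domains

Let $A=xs$ with $0<x<1$. Since $W\le a_0$, the difference $N_h(A,t)-N_d(A,t)$ is the density of clusters with
$$W\le A+s<a_0.$$
Such a cluster has a hole larger than $s$, for otherwise $W=a_0$. It cannot have two, for then $W>2s$. Thus $a_1>s$ and $W=a_0-a_1+s$, which implies $a_0-a_1\le A$.

The cluster is therefore a thin ring, and thin rings are rare. Let $\gamma$ be a lattice polygon of diameter $d$ and area $a$. Given that it is a hull, let $\hat a$ be the area of the next hull around it. Appendix A shows that
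$$P(\hat a-a\le A\mid\gamma\text{ is a hull})\le C\exp\Big(-\frac{c\,d^2}{A+d}\Big).\tag{21}$$
Each of our clusters is identified by its large hole, for which $d>r$. Summing over these holes gives, at finite time,
$$0\le N_h(A,t)-N_d(A,t)\le C\,N_h(0,t)\exp\Big(-\frac{c\,s}{A+r}\Big).\tag{22}$$
Letting $t\to\infty$ and using Eq. (7) yields the upper bound in Eq. (3).

For the lower bound, place three consecutive rings of width $w=xr/100$ around $B(0,r)$. With probability at least $e^{-C/x}$ they contain circuits of signs $-,+,-$. The cluster of the middle circuit then has $a_1\ge\pi s$ and $a_0\le\pi(r+3w)^2$. It follows that $a_0-a_1\le A$, and hence $W\le A+s<a_0$. The construction occupies an area of order $s$, so these clusters have density at least $cs^{-1}e^{-C/x}$. This completes the proof of Eq. (3).

We can now test Eq. (2). It corresponds to
$$F(x)=\frac{91}{48}\,c_d\,\theta\,(1+\theta x)^{-96/91},\qquad\theta=\lambda/\lambda_d.$$
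By Eq. (3), its Taylor series would have to be that of $2c_h/(1+x)$. The first two coefficients force $\theta=91/96$ and $c_d=(96/91)^2c_h\approx0.0256$. The third would then require $187/96=2$. Equation (2) is therefore not exact for any $c_d$ and $\lambda_d$. The mismatch in this coefficient is below $3\%$, and $0.0256$ is close to the value $0.025$ used in Ref. [3], in keeping with the good fits found there.

### C. Large domains

We use the second moment method, as is usual for cluster volumes [20]. Let $D_f=2-\eta=91/48$. The argument $x\ge1$ is fixed and $t$ is large, so that Eq. (9) applies on all scales that appear.

Consider two discs of radius $r$ whose centres are a distance $d$ apart. Suppose that each is joined to distance $\rho/2$ by a path of one sign. Then two disjoint annuli are crossed from scale $r$ to scale $d$, and a third from scale $d$ to scale $\rho$. By independence, the probability is at most
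$$C\Big(\frac rd\Big)^{2\eta}\Big(\frac d\rho\Big)^{\eta}=C\Big(\frac r\rho\Big)^{2\eta}\Big(\frac\rho d\Big)^{\eta},\tag{23}$$
where $d$ is replaced by $r$ if $d<r$ and by $\rho$ if $d>\rho$.

*Upper bound.* Put $R=rx^{1/D_f}$. By Eq. (8), clusters of diameter at least $R$ have density at most $C/R^2$. All other surviving clusters have diameter in $[\rho,2\rho)$ for some $\rho=2^jr<R$ with $j\ge0$.

Consider those that meet $B(0,\rho)$. Their domains at time $t$ are disjoint. By Sect. III A, these domains consist of points $y\in B(0,4\rho)$ for which $B(y,r)$ is joined to distance $\rho/2$ by a path of one sign. Let $Y$ be the total area of such points. Integrating Eq. (23) gives
$$\langle Y^2\rangle\le Cs^2(\rho/r)^{2D_f}.$$
If $n$ of the domains have area above $xs$, then $n\le n^2\le Y^2/(xs)^2$. Their density is thus at most $C\rho^{-2}(\rho/r)^{2D_f}x^{-2}$. As $D_f>1$, the sum over $\rho$ is dominated by its last term and is at most $C/R^2$. Hence $F(x)\le Cx^{-2/D_f}$.

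*Lower bound.* Let $R=ur$ with $u$ large. Place points $y_j$ on a grid of spacing $5r$ in $B(0,R/2)$. Call $y_j$ good if the ring $r<|y-y_j|<2r$ contains a $+$ circuit and $B(y_j,r)$ is joined by a $+$ path to the circle $|y|=2R$. Let $Z$ be the number of good points if the ring $R<|y|<2R$ contains a $+$ circuit, and let $Z=0$ otherwise.

Positive correlation and Eq. (9) give $\langle Z\rangle\ge cu^{D_f}$, while Eq. (23) gives $\langle Z^2\rangle\le Cu^{2D_f}$. By the Paley–Zygmund inequality, $Z\ge c_1u^{D_f}$ with probability at least $c$, for some $c_1>0$. Independently, the ring $3R<|y|<4R$ contains a $-$ circuit with probability at least $c$.

On these events, a single cluster inside $B(0,4R)$ contains all $Z$ small circuits. By Eq. (14) it has $W\ge c_1u^{D_f}s$. Taking $u$ to be a large enough multiple of $x^{1/D_f}$ makes its area at time $t$ exceed $xs$. Such clusters have density at least $c/R^2$, so $F(x)\ge cx^{-2/D_f}$.

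Since $2/D_f=96/91$, and $F(1)\le F(x)\le2c_h$ for $x\le1$, Eq. (4) is proved. The exponent in Eq. (2) is therefore exact.

## V. Magnetization and correlations

### A. The response to a bias

Set $b_2=0$ when $k<2$. Because $k\le3$, Eq. (18) implies
$$s\,\mathbf 1\{b_2\ge s\}\le\Psi\le1+2\min(b_2,s).\tag{24}$$
The response is thus controlled by the second largest bounded face. We take $1\le s\le\xi^2$.

*Upper bound.* Suppose that at most one arc leaves $B(0,R)$. If none does, all bounded faces lie in this disc. If one does, the unbounded face is one of the two faces adjacent to it, since otherwise $\gamma_0$, which encloses all the arcs, would lie in the disc. In both cases at most one bounded face leaves the disc, so $b_2\le\pi R^2$.

Consequently, $b_2>\pi R^2$ requires two arcs that leave the disc. The cells lining them supply four alternating arms. Equation (10) gives $P(b_2>a)\le Ca^{-5/8}$ for $a\le s$, and
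$$\langle\Psi\rangle\le1+2\int_0^sda\,P(b_2>a)\le Cs^{3/8}.$$

*Lower bound.* Require four alternating arms from the neighbours of $Q$ to distance $r$. Continue the two $+$ arms horizontally to $+$ circuits around the discs of radius $r$ centred at $(\pm5r,0)$. Continue the two $-$ arms vertically to a $-$ circuit in the ring $9r<|y|<10r$. By Sect. II B, this event $E$ has probability at least $cr^{-5/4}$ for large $r$.

On $E$, set $\sigma_0=-1$. The two $-$ arms and $Q$ form a chord of the $-$ circuit, and this chord separates the two $+$ circuits. They belong to distinct finite clusters, each with $Q$ adjacent to it and outside it. The hulls of these clusters are therefore boundaries of two bounded faces, and each encloses an area of at least $\pi s$. Hence $b_2\ge s$, and Eq. (24) gives $\langle\Psi\rangle\ge sP(E)\ge cs^{3/8}$. For bounded $s$ the same bound follows by prescribing finitely many spins.

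With Eq. (19), the two bounds give
$$\frac{\partial m(t)}{\partial m_0}\asymp(\lambda t)^{3/8}\qquad\text{for }\lambda t\ge1,\quad z=m_0(\lambda t)^{3/8}\le1.\tag{25}$$

### B. Growth and saturation

By symmetry, $m(t)=0$ when $m_0=0$. Integrating Eq. (25) over $m_0$ gives $m\asymp z$ for $z\le1$. For $z>1$, monotonicity in $m_0$ gives $c\le m\le1$. This proves Eq. (6). A small bias takes over at a time of order $m_0^{-8/3}$.

The final approach to saturation obeys
$$c\,e^{-Cz^{4/3}}\le1-m(t)\le C\,e^{-cz^{4/3}}\qquad(z\ge1),\tag{26}$$
where $z^{4/3}=r/\xi$. To see the upper bound, note that $\phi(y,t)=-1$ requires a $-$ cluster of diameter above $r$ that meets $B(y,r)$. Covering this disc by discs of radius $\xi$ bounds the probability by $C(r/\xi)^2e^{-cr/\xi}$.

For the lower bound, build two connected $-$ circuits around disjoint discs of radius $r$, along corridors of width of order $\xi$. Surround them by a $+$ circuit of size of order $r$. This has probability at least $ce^{-Cr/\xi}$. By Eqs. (13) and (14), it leaves a $-$ domain of area at least $s$ within a region of area of order $s$.

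The magnetization also has a scaling limit. In Eq. (15), the integral over $\epsilon s<a<s$ converges at fixed $z$, by Sect. IV A and the bound $aN^\pm(a)\le C$ that follows from Eq. (8). The remainder is $m(\epsilon t)$, which is at most $Cz\epsilon^{3/8}$ by Eq. (6). Letting $\epsilon\to0$ gives
$$m(t)\to\Phi(z)=\frac{16}3\int_0^z\frac{du}u\,[H(-u)-H(u)].\tag{27}$$
Equations (6) and (26) thus constrain the odd part of the hull function in Eq. (5).

### C. The Fisher–Huse exponent

Let $m_0=0$ and $G(y,t)=\langle\phi(y,t)\,\sigma_0\rangle$. Averaging first over $\sigma_0$ and using Eq. (17), we find
$$G(y,t)=P\big(y\in D(t)\big)\ge0.$$
The integral of $G$ over the plane is therefore $\langle\Psi\rangle$.

On the event $E$, the arcs cannot cross the outer $-$ circuit. By comparison with a circle, $D(t)$ then lies in $B(0,10r)$. This disc alone carries an integral of at least $sP(E)$. For large $t$ we conclude that
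$$\int d^2y\,G(y,t)\asymp r^{3/4},\qquad\frac1{r^2}\int_{|y|<10r}d^2y\,G(y,t)\asymp r^{-5/4}.\tag{28}$$

No scaling assumption enters Eq. (28). The exponent $\bar\lambda$ is conventionally defined by $G\simeq r^{-\bar\lambda}f(y/r)$, or by the growth $r^{2-\bar\lambda}$ of the zero-wavevector component of $G$ [1,7]. Either definition gives
$$\bar\lambda=\frac54.\tag{29}$$

The mechanism is simple. A fraction of order $t^{-5/8}$ of the initial spins have four arms reaching the coarsening length, and such a spin typically controls an area of order $\lambda t$. By Eq. (18), no spin controls more than $2\lambda t+1$.

## VI. Conclusions

We have analysed curvature-driven coarsening from independent spins on the triangular lattice. The results are the following.

(i) The domain area distribution obeys dynamic scaling, and its scaling function is the parameter-free loop average (20).

(ii) At small areas this function equals the hull function up to an essential singularity, which rules out Eq. (2) as an exact result. At large areas the exponent $\tau'=187/91$ is exact.

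(iii) The hull law (1) extends to biased initial states through the variable $m_0(A+\lambda t)^{3/8}$. The existence of this scaling function uses Ref. [17].

(iv) The magnetization grows as $m_0t^{3/8}$ and then saturates as a stretched exponential in time.

(v) The correlation with the initial state has the Fisher–Huse exponent $5/4$, both at zero wavevector and when averaged over the size of a domain.

We have not found $F$ or $H$ in closed form, nor the amplitudes in Eqs. (4) and (28). The strictly on-site law $G(0,t)\sim t^{-5/8}$ follows from Eq. (28) if the usual scaling form of $G$ holds down to $y=0$, but we have not proved that form. Applying the results to Glauber or Ginzburg–Landau dynamics rests, as in Ref. [3], on describing their walls by motion by curvature.

Equations (13) and (15) do not require independent spins. They should therefore also be a starting point for a quench from the critical temperature, once the percolation estimates are replaced by their Ising counterparts.

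## Appendix A: Thin domains

We prove Eq. (21) for $d\le K\xi$, with the convention $\hat a=\infty$ if no hull surrounds $\gamma$.

Condition on $\gamma$ being a hull and on its sign. Say that the cells lining its outside are $+$; the other case is identical. The conditioning fixes only the cells that border $\gamma$. Resample these cells to obtain an unconditioned configuration $\omega'$ that agrees with the true one elsewhere.

Let $\ell=k_0(A+d)/d$, where $k_0$ is a large constant. We may assume $\ell\le d/100$, since otherwise Eq. (21) holds by the choice of $C$.

Draw $n=\lfloor d/8\ell\rfloor$ parallel lines that meet $\gamma$, spaced by $8\ell$ and perpendicular to a diameter. Move in from infinity along line $j$, and stop at the first point $y_j$ at distance $\ell$ from $\gamma$. The discs $B(y_j,\ell)$ lie outside $\gamma$, and the discs $B(y_j,3\ell)$ are well separated.

Call $j$ a success if $\omega'$ contains

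- a $+$ circuit in the ring $\ell/4<|y-y_j|<\ell/2$,
- a $+$ circuit in the ring $2\ell<|y-y_j|<3\ell$, and
- a $+$ path joining them within $B(y_j,3\ell)$.

Successes are independent. Each has probability at least some $c_0>0$ that does not depend on $k_0$.

The curve $\gamma$ comes within distance $\ell$ of $y_j$ and has diameter above $6\ell$, so it crosses the outer circuit. There is thus a $+$ path of $\omega'$ from the inner circuit to a cell bordering $\gamma$. Stop it at the first such cell. That cell is outside $\gamma$, so the stopped path is $+$ in the true configuration too.

The inner circuit therefore belongs to the cluster that surrounds $\gamma$. It follows that $B(y_j,\ell/4)$ lies between $\gamma$ and the next hull, and each success adds at least $\pi\ell^2/16$ to $\hat a-a$.

By the Chernoff bound, there are at least $c_0n/2$ successes except with probability at most $e^{-c_0n/8}$. With that many successes,
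$$\hat a-a\ge c\,\ell d=c\,k_0(A+d)>A$$
for $k_0$ large enough. Since $n\ge c\,d^2/(A+d)$ once $k_0$ is fixed, Eq. (21) follows.

## Appendix B: Convergence of the area distributions

Measure lengths in units of $r$. By Eq. (8), hulls of diameter above $M$ contribute at most $C/M^2$ to Eq. (20). The rest of the sum is bounded by the number of hulls of diameter above $1$ in $B(0,M)$, which has a uniform exponential tail. It is therefore enough to prove convergence in probability of this truncated sum. We use a coupling in which the hulls converge almost surely to $\Gamma_z$.

Define the interior of a limiting loop as the set of points with nonzero winding number. By the crossing estimates, a given point lies within $\epsilon$ of a hull of diameter above $\delta$ with probability at most $C(\epsilon/\delta)^c$. The limiting loops therefore have zero Lebesgue measure.

Under uniform convergence of curves, winding numbers converge at every point off the limiting curve. The interiors thus converge in $L^1$, and so do enclosed areas and areas of overlap. Signs converge for loops of positive area. Two lattice interiors are either nested or disjoint, and their overlap distinguishes the two cases.

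It remains to exclude two distinct hulls that converge to the same interior of positive area. They would be nested, and the inner one would have $\hat a-a=o(s)$. By Eq. (21) and the bound on the number of large hulls, the probability of this in a bounded region tends to zero.

With probability tending to one, the hulls of macroscopic area in $B(0,M)$ are therefore in one-to-one correspondence with the limiting loops, and the correspondence preserves nesting. The expression in braces in Eq. (20) is a continuous function of finitely many of their areas. The truncated sum converges whenever $x$ and $M$ are not atoms of the limiting distributions of domain areas and diameters. Letting $M\to\infty$ completes the proof.

The condition in braces may be replaced by $\alpha_\gamma>\alpha$, for any $\alpha>0$, and the sign of $\gamma$ may be prescribed. The same argument then gives the convergence of the hull distributions.

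## References

[1] A. J. Bray, Adv. Phys. **43**, 357 (1994).

[2] J. J. Arenzon, A. J. Bray, L. F. Cugliandolo and A. Sicilia, Phys. Rev. Lett. **98**, 145701 (2007).

[3] A. Sicilia, J. J. Arenzon, A. J. Bray and L. F. Cugliandolo, Phys. Rev. E **76**, 061116 (2007); arXiv:0706.4314.

[4] J. Cardy and R. M. Ziff, J. Stat. Phys. **110**, 1 (2003).

[5] T. Blanchard, L. F. Cugliandolo, M. Picco and A. Tartaglia, arXiv:1705.06508.

[6] A. J. Bray and J. G. Kissner, J. Phys. A **25**, 31 (1992).

[7] A. J. Bray and B. Derrida, Phys. Rev. E **51**, R1633 (1995).

[8] D. S. Fisher and D. A. Huse, Phys. Rev. B **38**, 373 (1988).

[9] F. Liu and G. F. Mazenko, Phys. Rev. B **44**, 9185 (1991).

[10] D. Warkotsch, M. Henkel and W. Janke, arXiv:2607.11524.

[11] H. Kesten, Commun. Math. Phys. **109**, 109 (1987).

[12] P. Nolin, Electron. J. Probab. **13**, 1562 (2008).

[13] H. Du, Y. Gao, X. Li and Z. Zhuang, Commun. Math. Phys. (2024); arXiv:2205.15901.

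[14] G. F. Lawler, O. Schramm and W. Werner, Electron. J. Probab. **7**, no. 2 (2002), Theorem 1.2 and Sect. 3.

[15] S. Smirnov and W. Werner, Math. Res. Lett. **8**, 729 (2001).

[16] F. Camia and C. M. Newman, Commun. Math. Phys. **268**, 1 (2006).

[17] C.-L. Yao, arXiv:2611.15209.

[18] M. Gage and R. S. Hamilton, J. Diff. Geom. **23**, 69 (1986); M. A. Grayson, J. Diff. Geom. **26**, 285 (1987); L. C. Evans and J. Spruck, J. Diff. Geom. **33**, 635 (1991). For non-smooth initial curves, see J. Lauer, Geom. Funct. Anal. **23**, 1934 (2013).

[19] M. F. Sykes and J. W. Essam, J. Math. Phys. **5**, 1117 (1964).

[20] H. Kesten, Probab. Theory Relat. Fields **73**, 369 (1986); C. Borgs, J. T. Chayes, H. Kesten and J. Spencer, Commun. Math. Phys. **224**, 153 (2001).
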